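# Sharp singularity and corank probabilities for dense regular digraphs and Bernoulli matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the adjacency matrix of a uniformly random dense $d$-regular digraph on $n$ vertices is singular with probability $\binom nd^{-1+o(1)}$. More generally, it has corank at least $k$ with probability $\binom nd^{-(1+o(1))k}$, uniformly over all attainable $k$. The same proof shows that a random $n\times n$ sign matrix has corank at least $k$ with probability $(1/2+o(1))^{nk}$, uniformly for $1\le k<n$. This proves a conjecture of Hunter, Kwan, Sauermann and Sawhney.

## 1. Introduction

For an $n\times n$ matrix $A$, write $\operatorname{corank}A=n-\operatorname{rank}_{\mathbb R}A$. Let $\mathcal M_{n,d}$ be the set of $n\times n$ zero-one matrices with all row and column sums equal to $d$. These are the adjacency matrices of $d$-regular digraphs with loops allowed.

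### Previous results

**Regular digraphs.** Let $A$ be uniform on $\mathcal M_{n,d}$, with $\lambda n\le d\le(1-\lambda)n$. Cook [4] proved a polynomial bound on the singularity probability, and Jain, Sah and Sawhney [9] improved it to $2e^{-c_\lambda n}$. Liang, Yu and Yu [13] recently proved
$$\mathbb P(\operatorname{corank}A\ge k)\le2e^{-c_\lambda nk}\qquad(1\le k\le n).$$
The constants $c_\lambda>0$ are unspecified. To our knowledge, the correct exponent was not known for any $k$, including $k=1$.

**Independent entries.** Following work of Kahn, Komlós and Szemerédi [11], Tao and Vu [17] and others, Tikhomirov [18] proved that a random sign matrix is singular with probability $(1/2+o(1))^n$. Hu, Song and Wu [7] refined this to $(2+o(1))n^22^{-n}$.

For corank at least $k$, Rudelson [15] proved the bound $e^{-cnk}$ when $k\le c\sqrt n$. Hunter, Kwan, Sauermann and Sawhney [8] extended it to all $k$, and conjectured in [8, §1.1] that the probability is $(1/2+o(1))^{nk}$ for all $k$. The sharp exponent, also for Bernoulli$(p)$ entries with $p\le 1/2$, was known for fixed $k$ by Jain, Sah and Sawhney [10] and for $k=o(\sqrt{\log n})$ by Song and Wang [16].

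### New results

**Theorem 1.** *Fix $0<\lambda\le1/2$. Let $\lambda n\le d\le(1-\lambda)n$, and let $A$ be uniform on $\mathcal M_{n,d}$. Then*
$$\mathbb P(A\text{ is singular})=\binom nd^{-1+o(1)}.$$
*More generally,*
$$\mathbb P(\operatorname{corank}A\ge k)=\binom nd^{-(1+o(1))k},$$
*uniformly in $d$ and in all $k\ge1$ for which the event is nonempty. For fixed $\varepsilon>0$ and large $n$, this includes every $k\le(1-\varepsilon)n$.*

**Theorem 2.** *If $A$ has independent uniform $\pm1$ entries, then, uniformly for $1\le k\le n-1$,*
$$\mathbb P(\operatorname{corank}A\ge k)=(1/2+o(1))^{nk}.$$
*If $A$ has independent Bernoulli$(p)$ entries, with $0<p\le1/2$ fixed, then this probability is $(1-p+o(1))^{nk}$, uniformly for $1\le k\le n$.*

In particular, there are $2^{rn+o(n(n-r))}$ zero-one $n\times n$ matrices of real rank at most $r<n$. The theorems determine the exponential rate. We do not obtain asymptotics as precise as those of [7] for $k=1$.

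### Method

A matrix of corank $k$ has at least $q^k$ kernel vectors modulo any prime $q$. We show that the expected number of kernel vectors of a suitable kind is $e^{o(n)}$, even when $\log q$ is almost the min-entropy of a row. Markov's inequality then gives the sharp rate. No step exposes a last row, which matters because the last row of a regular matrix is determined by the others.

This argument handles row spaces containing few zero-one vectors (§5). For the other row spaces we adapt the size of the prime to the row space (§§5–6). Coranks proportional to $n$ need a separate entropy argument (§7).

Several ideas come from earlier work.

- Counting vectors by choosing them at random is Tikhomirov's inversion of randomness [18]; see also [5]. High moments of a Fourier remainder are used for this purpose in [7], and Lemma 6 is a finite-field estimate of that kind.
- Sumset growth of large Fourier spectra goes back to Halász [6] and is used in [11, 17].
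- The thin/thick terminology, and growth exponential in $k$ inside a $k$-dimensional torus, appear in [8].
- Lemma 12 is related to results of Rao and Yehudayoff [14] and of Kupavskii and Weltge [12]. Its proof uses Bourgain's Hölder amplification [1]; see also [2].

Apart from textbook facts, the only external result we need is the enumeration formula of Canfield, Greenhill and McKay [3].

## 2. Setup

Fix $0<\lambda\le1/2$ and $0<\varepsilon<\lambda/10$. Constants may depend on $\lambda$ and $\varepsilon$, and $n$ is always sufficiently large. Logarithms and entropies are natural. Let $p\in[\lambda,1-\lambda]$, let $\beta$ be the Bernoulli$(p)$ law, and put $\sigma^2=p(1-p)$. We treat two models together.

- **(B)** $A$ has independent entries with law $\beta$. Put $\mu=\beta^{\otimes n}$ and $h=-\log\max(p,1-p)$.
- **(R)** $A$ is uniform on $\mathcal M_{n,d}$ and $p=d/n$. Let $\mu$ be uniform on the zero-one vectors with sum $d$, and put $h=-p\log p-(1-p)\log(1-p)$.

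In both models $\lambda\le h\le\log2$, and $A^{\mathsf T}$ has the same law as $A$. Also, $A$ is a matrix with independent rows of law $\mu$, conditioned on an event whose probability we call $Z$. In (B), $Z=1$.

The main work is the following upper bound.

**Theorem 3.** *In both models, for all $1\le k\le n$,*
$$\mathbb P(\operatorname{corank}A\ge k)\le e^{-(h-4\varepsilon)nk}.$$

In (R), put $b_n=\mathbb P(\operatorname{Bin}(n,p)=d)\sim(2\pi\sigma^2n)^{-1/2}$. In both models,
$$\beta^{\otimes n}(x)\le e^{-hn},\qquad\mu(x)\le ne^{-hn}\qquad(x\in\operatorname{supp}\mu).\tag{1}$$
We often use Odlyzko's observation that an affine subspace of dimension $r$, over any field, contains at most $2^r$ zero-one vectors.

**Enumeration.** Consider (R). Suppose that $\varepsilon n/2\le m\le n$ and that the integers $t_j=pm+O(\sqrt n)$, $j\in[n]$, have sum $md$. By [3, Theorem 1], the number of $m\times n$ zero-one matrices with row sums $d$ and column sums $t_j$ is
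$$\Theta(1)\binom{mn}{md}^{-1}\binom nd^m\prod_j\binom m{t_j}.$$
Equivalently,
$$\mu^{\otimes m}(\text{the column sums are }t_1,\dots,t_n)=\Theta(n)\prod_j\mathbb P(\operatorname{Bin}(m,p)=t_j).\tag{2}$$
In particular,
$$Z=\Theta(n)\,b_n^n=e^{o(n)}(2\pi\sigma^2n)^{-n/2}\ge n^{-n}.\tag{3}$$

**Fourier notation.** Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$, and let $\|x\|$ be the distance from $x$ to $\mathbb Z$. For a measure $\nu$ on zero-one vectors, put $\hat\nu(\theta)=\sum_x\nu(x)e(\langle x,\theta\rangle)$. The function $\chi(x)=1-p+pe(x)$ satisfies
$$|\chi(x)|\le e^{-\sigma^2(1-\cos2\pi x)}\le e^{-4\lambda\|x\|^2}.\tag{4}$$
We have
$$\hat\mu(\theta)=\int_{\mathbb T}\prod_{j=1}^n\chi(\theta_j+\alpha)\,d\tau(\alpha),\tag{5}$$
where $\tau$ is the point mass at $0$ in (B), and $d\tau(\alpha)=b_n^{-1}e(-pn\alpha)\,d\alpha$ in (R). In both cases $\tau$ has total variation at most $n$.

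For $\theta\in\mathbb T^n$ and nonempty $I\subseteq[n]$, define
$$|\theta|_I=\min_{\alpha\in\mathbb T}\Big(\frac1{|I|}\sum_{j\in I}\|\theta_j-\alpha\|^2\Big)^{1/2},\qquad|\theta|_*=|\theta|_{[n]}.$$
These functions are even and satisfy the triangle inequality. By (4) and (5),
$$|\hat\mu(\theta)|\le ne^{-4\lambda n|\theta|_*^2}.\tag{6}$$

**Lemma 4.** *In (R), for $n/2\le m\le n$,*
$$\int_{\mathbb T^n}|\hat\mu|^m\le e^{n-m+o(n)}Z.$$
*Consequently, the joint law of any $u\le n/2$ columns of $A$ is pointwise at most $e^{u+o(n)}\mu^{\otimes u}$.*

*Proof.* The function $J(y)=\int_{\mathbb T}e^{-y(1-\cos2\pi\alpha)}d\alpha$ is decreasing, and $J(y)\sim(2\pi y)^{-1/2}$ as $y\to\infty$. With $R=R(\theta)=|\sum_je(\theta_j)|$,
$$\int_{\mathbb T}\exp\Big(-y\sum_j\big(1-\cos2\pi(\theta_j+\alpha)\big)\Big)d\alpha=e^{-y(n-R)}J(yR).\tag{7}$$
Taking $y=\sigma^2$ gives $|\hat\mu(\theta)|\le b_n^{-1}e^{-\sigma^2(n-R)}J(\sigma^2R)$. If $R\ge n-\sqrt n$, this is at most $(1+o(1))e^{-\sigma^2(n-R)}$. Otherwise it is at most $ne^{-\sigma^2\sqrt n}$, whose $m$th power is less than $Z$.

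Next take $y=m\sigma^2$ in (7) and integrate over $\theta$. This gives
$$\int_{\mathbb T^n}e^{-m\sigma^2(n-R)}d\theta\le\frac{J(m\sigma^2)^n}{J(n^2)}=e^{o(n)}(2\pi\sigma^2m)^{-n/2}.$$
The first assertion follows from (3) and $(n/m)^{n/2}\le e^{n-m}$.

For the second, view $A$ as independent columns conditioned on their sum. By Fourier inversion, the other $n-u$ columns have any prescribed sum with probability at most $\int|\hat\mu|^{n-u}$. ∎

## 3. Counting vectors modulo a prime

In this section $q\le e^{(h-\varepsilon)n}\le2^n$ is prime and $v$ is uniform in $\mathbb F_q^n$. Regard $v/q$ as a point of $\mathbb T^n$, and define
$$S_I(v,\eta)=\{\xi\in\mathbb F_q:|\xi v/q|_I\le\eta\},\qquad S(v,\eta)=S_{[n]}(v,\eta).$$
Fix $0<\gamma<1/4$ with $(2/\lambda)^{2\gamma}\le e^\varepsilon$.

**Lemma 5.** *There are constants $\eta_0,L_0>0$ such that, whenever $|I|\ge\gamma n$ and $L\ge L_0$,*
$$\mathbb P_v\big(|S_I(v,\eta_0)|\ge L\big)\le L^{-0.99|I|}.$$

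*Proof.* We show that almost all coordinates $v_j$, $j\in I$, lie in a small set drawn from a small family. Choose a large integer $K$, then a small $\eta_0$, then a large $L_0>K+1$. We may assume $q\ge L$.

Let $\psi(x)=\cos^{2K}(\pi x)$. This trigonometric polynomial has degree $K$. Its Fourier coefficients are nonnegative and sum to $1$, and its constant coefficient $\psi_0$ is at most $K^{-1/2}$.

Suppose that $S=S_I(v,\eta_0)$ has size at least $L$. For each $\xi\in S$, round a minimizing shift to the nearest multiple $\alpha_\xi$ of $1/q$. This at most doubles its distance to each $\xi v_j/q$, so
$$\frac1{|I|}\sum_{j\in I}\|\xi v_j/q-\alpha_\xi\|^2\le4\eta_0^2.\tag{8}$$
For $x\in\mathbb F_q$, put $\psi_\xi(x)=\psi(\xi x/q-\alpha_\xi)$ and $f(x)=\mathbb E_{\xi\in S}\psi_\xi(x)$. For each $0<|a|\le K$, the characters $x\mapsto e(a\xi x/q)$, $\xi\in S$, are orthonormal. Hence $\mathbb E_x|f(x)-\psi_0|^2\le1/L$. It follows that $f(x)\le2K^{-1/2}$ outside a set of density at most $K/L$.

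Sample $\xi_1,\dots,\xi_t$ independently from $S$, where $t=\lceil2\log L/\log(\sqrt K/16)\rceil$, and put
$$B=\Big\{x\in\mathbb F_q:\frac1t\sum_{i=1}^t\psi_{\xi_i}(x)\ge\frac34\Big\}.$$
If $x\in B$, at least half of the numbers $\psi_{\xi_i}(x)$ are at least $1/2$. When $f(x)\le2K^{-1/2}$, this has probability at most $2^t(4K^{-1/2})^{t/2}\le1/L$. So some sample gives $|B|\le(K+1)q/L$.

Since $1-\psi(x)\le\pi^2K\|x\|^2$, (8) and Markov's inequality show that, for every sample, at most $16\pi^2K\eta_0^2|I|\le0.001|I|$ indices $j\in I$ have $v_j\notin B$.

The set $B$ is determined by the pairs $(\xi_i,\alpha_{\xi_i})$. For large $K$, there are at most $q^{2t}\le4^nL^{0.001|I|}$ choices. The probability in the lemma is therefore at most
$$4^nL^{0.001|I|}\,2^{|I|}\Big(\frac{K+1}L\Big)^{0.999|I|}\le L^{-0.99|I|}.\qquad∎$$

The next lemma is the source of the sharp constant $h$.

**Lemma 6.** *There is a constant $c>0$ with the following property. Let $n^{-1/4}\le\eta\le\eta_0/2$, $\phi\in\mathbb T^n$ and $g:\mathbb F_q\to[0,1]$. With probability at least $1-e^{-c\eta^2n^2}$ over $v$,*
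$$\Big|\sum_{\xi\in\mathbb F_q}g(\xi)\hat\mu(\phi+\xi v/q)\Big|\le\sum_{\xi:\,|\phi+\xi v/q|_*\le\eta}g(\xi)\,|\hat\mu(\phi+\xi v/q)|+n^{-3}.\tag{9}$$

*Proof.* Choose an even integer $m\in[\gamma n,2\gamma n]$ and put $I=[m]$. Let $\nu$ be the restriction of $\beta^{\otimes I^c}$ to those vectors that extend to a point of $\operatorname{supp}\mu$. As in (5),
$$\hat\mu(\theta)=\int\prod_{j\in I}\chi(\theta_j+\alpha)\;\hat\nu(\theta_{I^c}+\alpha\mathbf 1)\,d\tau(\alpha).\tag{10}$$
By (1), the atoms of $\nu$ are at most $\lambda^{-m}e^{-hn}$. Thus every subspace of $\mathbb F_q^{I^c}$ of dimension at most $m$ has $\nu$-measure at most $(2/\lambda)^me^{-hn}\le1/q$. Summing over $x_m,\dots,x_1$ in turn, each sum contributes a factor at most $1+q\cdot q^{-1}$, and so
$$\sum_{x_1,\dots,x_m}\nu(x_1)\cdots\nu(x_m)\,q^{m-\operatorname{rank}_{\mathbb F_q}(x_1,\dots,x_m)}\le2^m.$$

Consequently, for any $a:\mathbb F_q\to\mathbb C$ and $\phi'\in\mathbb T^{I^c}$,
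$$\mathbb E_{v_{I^c}}\Big|\sum_\xi a(\xi)\hat\nu(\phi'+\xi v_{I^c}/q)\Big|^m\le(2\|a\|_\infty)^m.\tag{11}$$
Indeed, expand the power and each $\hat\nu$. Averaging over $v_{I^c}$ leaves only the terms with $\sum_i(-1)^i\xi_ix_i=0$. For given $x_1,\dots,x_m$, there are exactly $q^{m-\operatorname{rank}(x_1,\dots,x_m)}$ such tuples $(\xi_i)$.

Let $\mathcal A=\{\xi:|\phi+\xi v/q|_I\le\eta\}$, which depends only on $v_I$. Condition on $v_I$. By (4), (10), (11) and Minkowski's inequality, the sum $\sum_{\xi\notin\mathcal A}g(\xi)\hat\mu(\phi+\xi v/q)$ has $L^m$ norm at most $2ne^{-4\lambda\eta^2m}$. Its modulus therefore exceeds $n^{-3}/2$ with probability at most
$$\big(4n^4e^{-4\lambda\eta^2m}\big)^m\le e^{-\lambda\eta^2m^2}.$$

Finally, $\mathcal A-\mathcal A\subseteq S_I(v,\eta_0)$. By Lemma 5, $|\mathcal A|\le e^{\lambda\eta^2n}$ except with probability $e^{-0.99\lambda\eta^2nm}$. When this bound holds, (6) shows that the $\xi\in\mathcal A$ with $|\phi+\xi v/q|_*>\eta$ contribute at most $ne^{-3\lambda\eta^2n}\le n^{-3}/2$. ∎

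## 4. Flat kernel vectors

Fix a sufficiently small constant $\delta>0$. Call a vector *flat* if it is constant outside a set of at most $\delta n$ coordinates.

**Lemma 7.** *Let $1\le k\le\delta n$ and let $q$ be prime. Assume that $q>n$ or $k\ge1/\varepsilon$. There is an event $\mathcal F_q$ with*
$$\mathbb P(\mathcal F_q)\le e^{-(h-3\varepsilon)nk}$$
*outside which the following holds. In every subspace $W\subseteq\ker_{\mathbb F_q}A$ of dimension at least $k$, the proportion of flat vectors is at most $2(4/q)^{\lceil\varepsilon k\rceil/2}$.*

*Proof.* Put $k_0=\lceil\varepsilon k\rceil$, $k_1=k-k_0+1>(1-\varepsilon)k$ and $u=\lfloor10\delta n\rfloor$. Let $\mathcal F_q$ be the event that, for some $U\subseteq[n]$ of size $u$, the kernel vectors that are constant outside $U$ form a space of dimension at least $k_1$.

*The probability of $\mathcal F_q$.* Fix $U$. In (B), consider the columns indexed by $U$ together with the sum of all other columns. At least $k_1$ of these $u+1$ independent vectors must lie in the span of their predecessors. Each has a law that is a mixture of translates of $\mu$.

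In (R), write $A^{(j)}$ for the columns. A kernel vector $w$ equal to $a$ outside $U$ gives
$$\sum_{j\in U}(w_j-a)A^{(j)}=-ad\,\mathbf 1.$$
The map $w\mapsto(w_j-a)_{j\in U}$ kills only constant vectors. If $q>n$, no nonzero constant vector lies in the kernel of $A$. If $k\ge1/\varepsilon$, then $k_1-1\ge(1-2\varepsilon)k$. In either case, at least $(1-2\varepsilon)k$ columns in $U$ lie in the span of $\mathbf 1$ and their predecessors in $U$.

By (1), Odlyzko's observation and Lemma 4, in both models
$$\mathbb P(\mathcal F_q)\le\binom nu e^{u+o(n)}2^{u+1}\big(2^{u+1}ne^{-hn}\big)^{(1-2\varepsilon)k}\le e^{-(h-3\varepsilon)nk},$$
provided $\delta$ is small enough.

*The proportion of flat vectors.* Suppose that $\mathcal F_q$ fails. We greedily choose $\ell=\lceil4\delta n/k_0\rceil$ blocks of $k_0$ pairs of coordinates, with all pairs disjoint. We require that, within each block, the functionals $w\mapsto w_i-w_j$ given by its pairs $\{i,j\}$ are linearly independent on $W$.

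This uses at most $u$ coordinates. If the process got stuck, the functionals already in the current block would cut out a subspace of $W$ of dimension at least $k_1$ whose vectors are constant on the unused coordinates. That would imply $\mathcal F_q$.

A flat vector has nonzero difference on at most $\delta n$ pairs. So in at least half of the blocks, at least half of its differences vanish. For uniform $w\in W$, a given block has this property with probability at most $2^{k_0}q^{-k_0/2}$. Markov's inequality completes the proof. ∎

## 5. The first moment

For $v\in\mathbb F_q^n$, put $\rho(v)=\mu\{x:\langle x,v\rangle=0\}$. Define
$$\mathcal V_q=\{v\in\mathbb F_q^n:v\text{ is not flat and }q\rho(v)\le n^4\}.$$

**Proposition 8.** *For every prime $q$ with $n<q\le e^{(h-\varepsilon)n}$,*
$$\sum_{v\in\mathcal V_q}\mathbb P(Av=0)\le e^{o(n)},\qquad\sum_{v\in\mathcal V_q,\ q\rho(v)\ge2}\mathbb P(Av=0)\le n^{-n/8}.$$

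*Proof.* Since $Z\ge n^{-n}$, every $v\in\mathcal V_q$ satisfies the crude bound
$$\mathbb P(Av=0)\le Z^{-1}\rho(v)^n\le(n^5/q)^n.\tag{12}$$
Put $\eta=n^{-1/4}$ and $L(v)=|S(v,2\eta)|\ge1$. Call $(v,\phi)$ *bad* if (9) fails with $g=1$, and *good* otherwise. For every $\phi$, the sum on the right of (9) has at most $L(v)$ terms, by the triangle inequality.

Let $\omega(v)=1$ in (B), and let $\omega(v)=q\,\mathbf 1\{\sum_jv_j=0\}$ in (R). In both cases $\omega$ has mean $1$. We claim that, for $v\in\mathcal V_q$,
$$\mathbb P(Av=0)\le e^{o(n)}q^{-n}\omega(v)L(v)^n+r(v),\qquad\sum_{v\in\mathcal V_q}r(v)\le n^{5n}e^{-cn^{3/2}},\tag{13}$$
with $r(v)\ge0$.

To prove this, define
$$\Psi_v(\phi)=\sum_{x:\langle x,v\rangle=0}\mu(x)e(\langle x,\phi\rangle)=\frac1q\sum_\xi\hat\mu(\phi+\xi v/q).$$
In (B) we have $\mathbb P(Av=0)=\Psi_v(0)^n$. The claim follows from (9) when $(v,0)$ is good, and from (12) and Lemma 6 otherwise.

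In (R), the probability is zero unless $\sum_jv_j=0$, because the column sums equal $d\not\equiv0\pmod q$. Fourier inversion for the column sums gives
$$\mathbb P(Av=0)\le Z^{-1}\int_{\mathbb T^n}|\Psi_v(\phi)|^n\,d\phi.$$
Let $r(v)$ be the contribution of the bad $\phi$. Since $|\Psi_v|\le\rho(v)\le n^4/q$, Lemma 6 and Fubini's theorem give the stated bound on $\sum r(v)$.

For good $\phi$, use $(x+n^{-3})^n\le3x^n+(2n^{-2})^n$ for $x\geq 0$, followed by Hölder's inequality:
$$|q\Psi_v(\phi)|^n\le3L(v)^{n-1}\sum_\xi|\hat\mu(\phi+\xi v/q)|^n+(2n^{-2})^n.$$
By Lemma 4 and (3), the integral of the right side is at most $e^{o(n)}qL(v)^nZ$. This proves (13).

By (13), the vectors with $L(v)=1$ contribute at most $e^{o(n)}$. If $L(v)=1$ and $q\rho(v)\ge2$, then $(v,0)$ is bad. By (12), such vectors contribute at most $n^{5n}e^{-cn^{3/2}}$.

It remains to treat $L(v)\ge2$. If $v$ is not flat, then $v_i\ne v_j$ for at least a proportion $\delta$ of the pairs $(i,j)$. Hence
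$$\mathbb E_\xi|\xi v/q|_*^2\ge\tfrac14\,\mathbb E_{i,j}\mathbb E_\xi\|\xi(v_i-v_j)/q\|^2\ge\delta/64.$$
Put $\ell=\lceil2n^{1/5}\rceil$. Since $2\ell\eta=o(1)$, the set $S(v,2\ell\eta)$ is not all of $\mathbb F_q$. It contains the $\ell$-fold sumset of $S(v,2\eta)$, so the Cauchy–Davenport theorem gives
$$|S(v,\eta_0)|\ge\ell(L(v)-1)\ge n^{1/5}L(v).$$
By Lemma 5, for each $L\ge2$ there are at most $q^n(n^{1/5}L)^{-0.99n}$ non-flat vectors with $L(v)\ge L$.

Use (13) for $2\le L(v)\le n^6$ and (12) for $L(v)>n^6$. Since $\omega\le2^n$, the total contribution is at most
$$e^{O(n)}\sum_{2\le L\le n^6}L^{0.01n}n^{-0.198n}+n^{5n}e^{-cn^{3/2}}+n^{5n-5.94n}\le e^{O(n)}n^{-0.138n}.$$
Both assertions follow. ∎

We now pass from $\mathbb Q$ to $\mathbb F_q$. Let $V$ be the rational row space of $A$, and let $\Lambda=\mathbb Z^n\cap\ker A$. The lattice $\Lambda$ is primitive. Hence, for every prime $q$, its reduction $W_q\subseteq\ker_{\mathbb F_q}A$ has dimension $\operatorname{corank}A$.

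Put $Q_j=2^{-j-1}e^{(h-\varepsilon)n}$. Partition the event $\{\operatorname{corank}A\ge k\}$ into a *thin* part $\mathcal E_0$ and *thick* parts $\mathcal E_j$, $j\geq 1$, defined by
$$\mathcal E_0:\ Q_0\mu(V)\le n^3,\qquad\qquad\mathcal E_j:\ n^3/2<Q_j\mu(V)\le n^3.$$
Only indices with $Q_j>n^3/2$ occur, so $j\le n$.

**Proposition 9.** *For $1\le k\le\delta n$,*
$$\mathbb P(\mathcal E_0)\le3e^{-(h-3\varepsilon)nk},\qquad\mathbb P(\mathcal E_j)\le2e^{-(h-3\varepsilon)nk}+2n^{-n/8}\quad(j\ge1).$$

*Proof.* Fix $j\ge0$, put $Q=Q_j$, and fix $A\in\mathcal E_j$. Choose a uniformly random prime $q\in[Q,2Q]$ and then a uniformly random $v\in W_q$.

Let $x\in\{0,1\}^n\setminus V$. Adjoin $x$ to a maximal independent set of rows of $A$, and expand a nonzero maximal minor along $x$. This gives $z\in\Lambda$ with $0<|\langle x,z\rangle|\le n^n$.

There are at least $Q/(2\log Q)$ primes in $[Q,2Q]$, and at most $n\log n/\log Q$ of them divide $\langle x,z\rangle$. For every other prime, $\langle x,v\rangle$ is uniform on $\mathbb F_q$. Thus $\mathbb P_{q,v}(\langle x,v\rangle=0)\le n^2/Q$, and
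$$\mathbb E_{q,v}[q\rho(v)]\le2Q\big(\mu(V)+n^2/Q\big)\le4n^3.$$
So $q\rho(v)>n^4$ with probability at most $4/n$. By Lemma 7, the probability that $v$ is flat and $A\notin\mathcal F_q$ is at most $4Q^{-1/2}$. Since $|W_q|\ge q^k$, we obtain
$$\frac12\le\mathbb E_q\Big[\mathbf 1\{A\in\mathcal F_q\}+q^{-k}|W_q\cap\mathcal V_q|\Big].$$
If $j\ge1$, every $v\in W_q$ also satisfies $q\rho(v)\ge q\mu(V)\ge2$.

Now take the expectation over $A$ on the event $\mathcal E_j$, and apply Lemma 7 and Proposition 8. The first term contributes at most $e^{-(h-3\varepsilon)nk}$. The second contributes at most $e^{o(n)}Q_0^{-k}$ if $j=0$, and at most $n^{-n/8}$ if $j\ge1$. ∎

For $k\le\frac18\log n$ we have $n^{-n/8}\le e^{-nk}$. Thus Proposition 9 already proves Theorem 3 in this range, including the sharp singularity bound.

## 6. Thick row spaces of intermediate corank

**Proposition 10.** *There is a constant $0<\kappa\le\delta$ such that, for $\frac18\log n\le k\le\kappa n$ and $j\ge1$,*
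$$\mathbb P(\mathcal E_j)\le2e^{-(h-3\varepsilon)nk}.$$

*Proof.* Fix a prime $s$ with $(s/4)^{\varepsilon/2}\ge e^{100}$. Then fix $\eta>0$ with $5s\eta\le\eta_0$ and $(8s\eta)^2\le\delta$. Put $\kappa=\min(\delta,c\eta^2/99)$, with $c$ from Lemma 6.

Fix a prime $q\in[Q_j,2Q_j]$ and put $N=\lfloor q/(4n)\rfloor$. Identify $\mathbb F_q$ with the integers in $(-q/2,q/2)$, and let $g(\xi)=\max(0,1-|\xi|/N)$.

Let $\mathcal X$ be the set of $v\in\mathbb F_q^n$ for which (9) fails with these $g,\eta$ and $\phi=0$, or for which $|S(v,\eta_0)|\ge e^{100k}$. By Lemmas 5 and 6,
$$|\mathcal X|\le2e^{-99nk}q^n.$$
Put $\mathcal H_v=\{x\in\{0,1\}^n:\|\langle x,v\rangle/q\|\le n/q\}$.

**Claim.** *If $A\in\mathcal E_j\setminus\mathcal F_s$, there is $v\in\mathcal X$ such that $\mu(\mathcal H_v)\le n^4/q$ and all rows of $A$ lie in $\mathcal H_v$.*

The proposition follows from the claim and Lemma 7. Indeed, since $\log n\le8k$, a union bound gives
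$$\mathbb P(\mathcal E_j\setminus\mathcal F_s)\le|\mathcal X|\,Z^{-1}(n^4/q)^n\le2e^{-99nk}n^{5n}\le e^{-nk}.$$

To prove the claim, fix such an $A$. Let $T=\ker_{\mathbb R}A/\Lambda$, a connected subtorus of $\mathbb T^n$, with Haar probability measure $\operatorname{vol}$. Choose $\theta\in T$ at random, and define $v=v(\theta)$ by $v_i=\lfloor q\theta_i\rfloor\bmod q$. Then $\|\theta_i-v_i/q\|\le1/q$.

Every zero-one vector in $V$ lies in $\mathcal H_v$. For a zero-one vector $x\notin V$, the value $\langle x,\theta\rangle$ is uniform on $\mathbb T$, so $\mathbb P_\theta(x\in\mathcal H_v)\le4n/q$. Hence
$$\mathbb E_\theta\,\mu(\mathcal H_v)\le\mu(V)+4n/q\le3n^3/q.$$
By Markov's inequality, it suffices to show that $\mathbb P_\theta(v\in\mathcal X)\ge1/2$. Suppose not, and put
$$\Omega=\{\theta\in T:|\theta|_*\le2\eta\}.$$

*Step 1: $\Omega$ is not small.* The Fejér kernel $\sum_\xi g(\xi)e(\xi y)$ is nonnegative, and it is at least $N/2$ when $\|y\|\le1/(4N)$. Since $n/q\le1/(4N)$,
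$$\sum_\xi g(\xi)\hat\mu(\xi v/q)\ge\frac N2\,\mu(\mathcal H_v)\ge\frac N2\,\mu(V)\ge\frac{n^2}{20}.$$
If $v\notin\mathcal X$, then (9) gives at least $n^2/20-2$ integers $\xi$ with $0<|\xi|<N$ and $|\xi v/q|_*\le\eta$. Each satisfies $\xi\theta\in\Omega$, because $N/q\le1/n$. For $\xi\ne0$, the point $\xi\theta$ is Haar distributed on $T$. Taking expectations gives $2N\operatorname{vol}(\Omega)\ge\frac12(n^2/20-2)$. In particular,
$$N\operatorname{vol}(\Omega)\ge2.$$

*Step 2: multiplication by $s$ expands $\Omega$.* The $s$-torsion subgroup of $T$ is $T[s]=\{w/s:w\in W_s\}$. If two points of $\Omega$ differ by $w/s$, then $|w/s|_*\le4\eta$. For any $\alpha\in\mathbb T$, at most one multiple of $1/s$ is at distance less than $1/(2s)$ from $\alpha$. So $w$ is constant outside at most $(8s\eta)^2n\le\delta n$ coordinates, and is flat.

By Lemma 7, $\Omega$ therefore occupies a proportion at most $2e^{-100k}$ of each coset of $T[s]$. Put $\Omega'=\{s\theta:\theta\in\Omega\}$. Multiplication by $s$ preserves Haar measure, and the preimage of $\Omega'$ is $\Omega+T[s]$. Hence
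$$\operatorname{vol}(\Omega')=\operatorname{vol}(\Omega+T[s])\ge\tfrac12e^{100k}\operatorname{vol}(\Omega)\ge e^{100k}/N.$$

*Step 3: every $v(\theta)$ lies in $\mathcal X$.* Fix $\theta\in T$. By averaging, some translate of $\Omega'$ contains $\xi\theta$ for at least $e^{100k}$ integers $0\le\xi<N$. Subtracting the smallest gives at least $e^{100k}$ integers $0\le\xi<N$ with $|\xi\theta|_*\le4s\eta$. Each satisfies
$$|\xi v(\theta)/q|_*\le4s\eta+1/n\le\eta_0.$$
Thus $v(\theta)\in\mathcal X$ for every $\theta$, a contradiction. ∎

## 7. Linear corank

**Proposition 11.** *In both models, uniformly in $k$,*
$$\mathbb P(\operatorname{corank}A\ge k)\le e^{-hnk+o(n^2)}.$$

We expose the matrix in growing corners. The key fact is that a new row and a new column which do not raise the rank have, together, not many more unpredictable coordinates than the current rank.

Write $\mathrm H$ for entropy and $\mathrm I$ for mutual information. For a random vector $a$, call coordinate $j$ *active* at the outcome $x$ if the conditional law of $a_j$, given $a_{<j}=x_{<j}$, has entropy greater than $1$. Let $\operatorname{act}(a)$ be the number of active coordinates at the realized outcome. Whether $j$ is active depends only on the earlier coordinates.

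For a matrix $B$, the formula $[x^{\mathsf T}B,By]=x^{\mathsf T}By$ defines a nondegenerate pairing between its row space and its column space.

**Lemma 12.** *Fix $K\ge1$ and $0<\zeta<1$. Let $s$ be a sufficiently large prime, and let $n$ be large in terms of $K,\zeta,s$. Let $B$ be a matrix of rank $r$ over $\mathbb F_s$ with at most $n$ rows and at most $n$ columns. Let $a$ and $b$ be jointly distributed random vectors in its row space and column space, respectively. If $[a,b]$ takes at most $K$ values, then*
$$\mathbb E\operatorname{act}(a)+\mathbb E\operatorname{act}(b)\le r+\zeta n\big(1+\mathrm I(a;b)\big).$$

*Proof.* Fix integers $i,j$ with $i+j>r+\zeta n/2$. Let $\nu$ be the law of $a$ restricted to $\{\operatorname{act}(a)=i\}$, without normalization. Define $\nu'$ in the same way from $b$ and $j$. Let $\ell=\ell(s,\zeta)$ be large. Let $f$ be the convolution of $\ell$ copies of $\nu$ and $\ell$ copies of its reflection, and define $f'$ likewise from $\nu'$.

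We first show that
$$\|f\|_\infty\le(2/s)^{i-\zeta n/8},\qquad\|f'\|_\infty\le(2/s)^{j-\zeta n/8}.\tag{14}$$
Take $2\ell$ independent copies of $a$, with its original law, and let $\Sigma$ be the sum of the first $\ell$ minus the sum of the rest. Reveal all copies one coordinate at a time. Call a coordinate *rich* if it is active for at least $\zeta\ell/4$ copies. If every copy has $i$ active coordinates, then double counting gives at least $i-\zeta n/8$ rich coordinates.

By compactness and the primality of $s$, the nontrivial Fourier coefficients of laws on $\mathbb F_s$ with entropy at least $1$ have modulus bounded away from $1$. For large $\ell$, a rich coordinate of $\Sigma$ therefore has conditional atoms at most $2/s$. So, for each fixed $z$, the process
$$\mathbf 1\{\Sigma\text{ agrees with }z\text{ so far}\}\cdot(s/2)^{\#\{\text{rich coordinates so far}\}}$$
is a supermartingale. Now $f(z)$ is the probability that $\Sigma=z$ and every copy has $i$ active coordinates. This proves (14) for $f$, and the proof for $f'$ is the same.

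For $\xi\ne0$, two applications of Hölder's inequality and then Parseval's identity give
$$\Big|\sum_{x,y}\nu(x)\nu'(y)e(\xi[x,y]/s)\Big|^{4\ell^2}\le\sum_{x,y}f(x)f'(y)e(\xi[x,y]/s)\le s^{r/2}\|f\|_2\|f'\|_2.$$
Here the norms use counting measure, so $\|f\|_2^2\le\|f\|_\infty$. By (14), the right side is at most $(4^ns^{-\zeta n/4})^{1/2}\le2^{-n}$ for large $s$. Thus, for every $z\in\mathbb F_s$,
$$(\nu\otimes\nu')\{[x,y]=z\}\le\|\nu\|_1\|\nu'\|_1/s+2^{-n/(4\ell^2)}.$$

Let $\mathcal B$ be the set of pairs of outcomes that have more than $r+\zeta n/2$ active coordinates in total and whose pairing is one of the possible values of $[a,b]$. Summing over $i,j,z$ shows that $\mathcal B$ has measure at most $2K/s$ under the product of the marginal laws. By the data processing inequality,
$$\mathrm I(a;b)\ge\mathbb P\big((a,b)\in\mathcal B\big)\log\frac s{2K}-\log2.$$
For large $s$, it follows that
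$$\mathbb P\big(\operatorname{act}(a)+\operatorname{act}(b)>r+\zeta n/2\big)\le\tfrac\zeta4\big(1+\mathrm I(a;b)\big).$$
Since $\operatorname{act}(a)+\operatorname{act}(b)\le2n$, the lemma follows. ∎

*Proof of Proposition 11.* Fix a large integer $t$, and put $\zeta=t^{-3}$ and $K=4^t$. Choose a prime $s>K$ as in Lemma 12. Implicit constants in this proof depend only on $\lambda$.

Assume that $P=\mathbb P(\operatorname{corank}A\ge k)>0$, and let $M$ be $A$ conditioned on this event. Its law is invariant under row permutations and under column permutations. From now on, ranks and spans are over $\mathbb F_s$. We still have $\operatorname{rank}M\le n-k$.

For a subarray $E$ of $M$, let $\mathrm D(E)$ be the relative entropy of its law with respect to the product of copies of $\beta$. We use the usual conditional version $\mathrm D(E\mid\cdot)$. By (3), in both models,
$$\mathrm D(M)=\log(1/P)+O(n\log n).\tag{15}$$

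For $x\in\{0,1\}$, put $w(x)=h$ in (B), and $w(x)=-\log\beta(x)$ in (R). In both models,
$$0\le w(x)\le-\log\beta(x)=O(1),$$
and every row and every column of $(w(M_{ij}))$ has average exactly $h$.

Put $N=\lfloor n/t\rfloor$. Let $M^{u,v}$ be the top left $tu\times tv$ corner of $M$, and put $R(u,v)=\mathbb E\operatorname{rank}M^{u,v}$. For $0\le u,v<N$, write
$$M^{u+1,v+1}=\begin{pmatrix}B&G\\F&C\end{pmatrix},\qquad B=M^{u,v}.$$
Let $X\subseteq[t]$ index the rows of $(F\ \ C)$ that lie in the row space of $(B\ \ G)$. Let $Y\subseteq[t]$ index the columns of $G$ that lie in the column space of $B$. Define
$$\Delta(u,v)=\mathbb E\big(2t-|X|-|Y|\big),\qquad\iota(u,v)=\mathrm I(F;G\mid B).$$

**Step 1: the cost of enlarging a corner.** We show that, for $u\le v$,
$$\mathrm D(M^{u+1,v+1})-\mathrm D(M^{u,v})\ge ht\big[t(u+v)-R(u,v)-v\Delta(u,v)\big]-O(n\sqrt t)-\zeta tn\,\iota(u,v).\tag{16}$$

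Let $F_X$ consist of the rows of $F$ in $X$, and let $G_Y$ consist of the columns of $G$ in $Y$. By the chain rule and $\mathrm H(X,Y)\le2t$, the left side of (16) is at least
$$\mathrm D(F\mid B)+\mathrm D(G\mid B)\ge\mathrm D(F_X\mid B,X,Y)+\mathrm D(G_Y\mid B,X,Y)-4t.\tag{17}$$

Condition on $(B,X,Y)$, and put
$$a=\sum_{i\in X}2^{i-1}F_{i\cdot},\qquad b=\sum_{j\in Y}2^{j-1}G_{\cdot j}.$$
These vectors lie in the row space and column space of $B$. The coordinates of $a$ encode the columns of $F_X$ injectively, and those of $b$ encode the rows of $G_Y$.

For $i\in X$ and $j\in Y$, write $(F_{i\cdot}\ \ C_{i\cdot})=x^{\mathsf T}(B\ \ G)$ and $G_{\cdot j}=By$. Then $[F_{i\cdot},G_{\cdot j}]=x^{\mathsf T}G_{\cdot j}=C_{ij}$. Hence $[a,b]\in\{0,\dots,K-1\}$.

Let $J$ and $J'$ be the sets of inactive coordinates of $a$ and $b$ under the conditional law. We have $\mathrm I(F;G\mid B,X,Y)\le\iota(u,v)+2t$. Applying Lemma 12 and averaging gives
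$$\mathbb E(|J|+|J'|)\ge t(u+v)-R(u,v)-\zeta n\big(1+2t+\iota(u,v)\big).\tag{18}$$

Expand $\mathrm D(F_X\mid B,X,Y)$ column by column. Every conditional relative entropy in the expansion is nonnegative. At an inactive column it is at least the conditional expected weight of that column minus $1$. Therefore
$$\begin{aligned}\mathrm D(F_X\mid B,X,Y)&\ge\mathbb E\sum_{j\in J}\sum_{i\in X}w(F_{ij})-n\\&\ge\mathbb E\sum_{j\in J}\sum_{i\le t}w(F_{ij})-\mathbb E\sum_{i\notin X}\sum_{j\le tv}w(F_{ij})-n.\end{aligned}$$
By permutation invariance, each inner sum in the last line is distributed as the sum of a sample without replacement from a bounded population with mean $h$. So each column sum differs from $ht$ by $O(\sqrt t)$ in $L^1$, and each row sum differs from $htv$ by $O(\sqrt n)$ in $L^1$. Adding these errors over all rows and columns of $F$ gives
$$\mathrm D(F_X\mid B,X,Y)\ge ht\,\mathbb E|J|-htv\,\mathbb E(t-|X|)-O(n\sqrt t).$$
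In the same way,
$$\mathrm D(G_Y\mid B,X,Y)\ge ht\,\mathbb E|J'|-htu\,\mathbb E(t-|Y|)-O(n\sqrt t).$$
Together with (17) and (18), these inequalities prove (16).

**Step 2: choosing a diagonal.** Put
$$\operatorname{err}(u,v)=\Delta(u,v)-\big(R(u+1,v+1)-R(u,v)\big).$$
We claim that these numbers are nonnegative and have sum at most $2n$.

Fix $v$ and restrict $M$ to its first $t(v+1)$ columns. Let $f_i$ be the probability that row $i+1$ is outside the span of the earlier rows. By permutation invariance, $f_i$ is nonincreasing, and
$$\mathbb E(t-|X|)=tf_{tu},\qquad R(u+1,v+1)-R(u,v+1)=\sum_{i=tu}^{tu+t-1}f_i.$$
The difference of these two quantities is nonnegative, and its sum over $u$ is at most $t$. The same argument for columns compares $\mathbb E(t-|Y|)$ with $R(u,v+1)-R(u,v)$. This proves the claim.

Hence there is an integer $0\le g\le\sqrt n$ such that, with $N'=N-g-1$,
$$\sum_{0\le u<N'}\operatorname{err}(u,u+g)\le2\sqrt n.\tag{19}$$

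**Step 3: the mutual information is small on average.** Put $\Gamma(u,v)=\mathrm H(F\mid B)$. Dropping $t$ rows from the conditioning and using permutation invariance gives
$$\Gamma(u+1,v+1)\le\mathrm H(F,C\mid B,G)\le\Gamma(u,v)-\iota(u,v)+t^2.$$
Since $\Gamma(0,g)\le t^2g$, telescoping yields
$$\sum_{0\le u<N'}\iota(u,u+g)\le t^2(g+N')\le tn.\tag{20}$$

**Step 4: summing.** Put $R_u=R(u,u+g)$ and $\Phi_u=tu^2-uR_u$. Then
$$\Phi_{u+1}-\Phi_u=t(2u+1)-R_u-(u+1)(R_{u+1}-R_u),$$
and $0\le R_{u+1}-R_u\le2t$. For $v=u+g$, the bracket in (16) is therefore at least
$$\Phi_{u+1}-\Phi_u-O(t\sqrt n)-N\operatorname{err}(u,u+g).$$
Sum (16) over $0\le u<N'$ and use (19) and (20):
$$\mathrm D(M)\ge ht\Phi_{N'}-O(tn^{3/2})-O(n^2/\sqrt t)-\zeta t^2n^2.$$
Since $tN'=n-O(t\sqrt n)$ and $R_{N'}\le n-k$,
$$t\Phi_{N'}=tN'(tN'-R_{N'})\ge nk-O(tn^{3/2}).$$
By (15), $\log(1/P)\ge hnk-O(n^2/\sqrt t)$ once $n$ is large in terms of $t$. As $t$ is arbitrary, the proposition follows. ∎

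## 8. Proofs of the theorems

*Proof of Theorem 3.* Let $\kappa$ be as in Proposition 10. For $k\le\kappa n$, Propositions 9 and 10 bound each of the at most $n+1$ probabilities $\mathbb P(\mathcal E_j)$ by $4e^{-(h-3\varepsilon)nk}$. Their sum is at most $e^{-(h-4\varepsilon)nk}$. For $k>\kappa n$, apply Proposition 11, whose error term $o(n^2)$ is then at most $\varepsilon nk$. ∎

*Proof of Theorem 1.* In (R), $\binom nd=e^{hn+o(n)}$. Since $\varepsilon$ is arbitrary, Theorem 3 gives the upper bound.

For the lower bound, first let $k\le(1-\varepsilon)n$. Put $g=\lceil k/\sqrt n\rceil$ and $m=n-k-g\ge\varepsilon n/2$. Let $x_1,\dots,x_g$ be the indicators of consecutive cyclic intervals of length $d$ in $\mathbb Z/n\mathbb Z$. Every coordinate of $x_1+\dots+x_i$ is within $1$ of $ip$.

Prescribe the first $k+g$ rows of $A$ to be $x_1,\dots,x_g,x_1,\dots$, repeated cyclically. This forces corank at least $k$. The remaining $m$ rows must have column sums
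$$t_j=pm+O(\min(k,\sqrt n)).$$
Then $(t_j-pm)^2/m=O(k/\sqrt n)$, so the local limit theorem gives
$$\mathbb P(\operatorname{Bin}(m,p)=t_j)\ge b_ne^{-O(k/\sqrt n)-o(1)}.$$
By (2) and (3), the prescribed rows occur with probability at least $\binom nd^{-(k+g)}e^{-o(nk)}$.

Permuting the columns gives $\binom nd$ disjoint events of this kind, one for each value of the first row. Since $g-1\le k/\sqrt n$,
$$\mathbb P(\operatorname{corank}A\ge k)\ge\binom nd^{-(k+g-1)}e^{-o(nk)}=\binom nd^{-(1+o(1))k}.$$

If $k>(1-\varepsilon)n$ and the event is nonempty, its probability is at least
$$|\mathcal M_{n,d}|^{-1}\ge\binom nd^{-n}\ge\binom nd^{-k/(1-\varepsilon)}.$$
Letting $\varepsilon\to0$ completes the proof. ∎

*Proof of Theorem 2.* For Bernoulli$(p)$ entries with $p\le1/2$, Theorem 3 gives the upper bound. The first $k$ rows vanish with probability $(1-p)^{nk}$, which gives the lower bound.

For a sign matrix, multiply rows and columns by signs so that the first row and first column consist of ones. Then subtract the first row from the others. This shows that the corank has the same law as that of an $(n-1)\times(n-1)$ Bernoulli$(1/2)$ matrix. The assertion follows from the Bernoulli case. ∎
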